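\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Np}{\mathrm{N}\mathfrak{p}}

\begin{document}

\title[Finite linear groups of arbitrary degree]
{Classifying finite linear groups of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

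\begin{abstract}
Let $n\geq 2$ be any integer. We construct a complete and irredundant
list of the finite subgroups of $\GL(n,\C)$ up to conjugacy, from
finitely many data that are computable from $n$. The Dirichlet series
counting the groups by order is a finite combination of products of
Dedekind zeta functions. Such lists and formulae exist for every
compact Lie group. The number of classes of irreducible groups of order
at most $x$ is asymptotic to $\kappa_nx(\log x)^{b(n)-1}$, with $b(n)$
explicit, and almost all of these groups are monomial and metabelian.
We also determine the exponent of growth in $q$ of the number of
classes of irreducible subgroups of $\GL(n,q)$. In particular, for
fixed $n$ and large $p$ there are fewer than $p^{n/4}$ affine primitive
permutation groups of degree $p^n$, and the constant $1/4$ is best
possible.
\end{abstract}

\maketitle

\section{Introduction}

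The finite subgroups of $\GL(n,\C)$ have been studied since the work of
Jordan, Klein, and Blichfeldt. For fixed $n$, the primitive groups fall
into finitely many conjugacy classes modulo scalars. The imprimitive
groups do not, and they are the reason that full lists are scarce.

We use the word \emph{classification} in the sense of B\'acskai,
Flannery, and O'Brien~\cite{BFO}. Each conjugacy class must be
represented exactly once, and each representative must carry a label
from which matrix generators can be read off.

Kov\'acs proposed that finite linear groups be classified in this way,
after the model of Conlon's list of $p$-groups of degree
$p$~\cite{Conlon}. Degree $4$ was treated by Flannery~\cite{Flannery}
and H\"ofling~\cite{Hoefling}. Dixon and Zalesskii~\cite{DZI,DZII}
studied subgroups of $\SL(p,\C)$ for prime $p$. The irreducible
monomial subgroups of $\GL(p,\C)$ are classified in \cite{BFO}, except
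for one family. One aim of the program is to list the irreducible
subgroups of $\GL(n,p)$, and thereby the affine primitive permutation
groups of degree $p^n$; see \cite{FO,Short} for small $n$.

Each of these classifications rests on features of its degree. The
submodules of the diagonal group are found by hand, and conjugacy by
non-monomial matrices is handled case by case. The extension problem is
solved in \cite{BFO} with the help of certain surjective endomorphisms,
which need not exist even in prime degree~\cite[\S 10]{BFO}. We know of
no earlier result on the form or the length of such a list in an
arbitrary degree.

We show that the program can be carried out over $\C$ in every degree
(Theorem~\ref{Classification}). The groups form finitely many families.
In each family, a label consists of a word accepted by a finite
automaton, a cocycle from a finite table, and freely chosen triangular
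matrices. Conjugacy is the action of one finite group on the labels.
The same is true for the finite subgroups of any compact Lie group, and
hence of $\SL(n,\C)$, $\mathrm{PGL}(n,\C)$, or any other complex
reductive group.

The lists can be counted exactly. Let $f_n(m)$ be the number of
conjugacy classes of irreducible subgroups of $\GL(n,\C)$ of order $m$.
Theorem~\ref{Zeta} expresses $\sum f_n(m)m^{-z}$ in finite terms
through Dedekind zeta functions. Theorem~\ref{Asymptotic} then gives
\[
\sum_{m\leq x}f_n(m)\sim\kappa_n\,x(\log x)^{b(n)-1},
\qquad
b(n)=\prod_{p^a\| n}\Big(1+\frac{p^a-1}{p-1}\Big),
\]
and identifies one family of monomial groups that contains almost all
of the irreducible groups. We evaluate $\kappa_n$ for squarefree $n$.

Over a prime field, a theorem of Pyber and Shalev~\cite{PS} bounds the
number of conjugacy classes of irreducible subgroups of $\GL(n,p)$ by
$p^{cn^2}$, with $c$ absolute; see also \cite{LMM}. For each fixed $n$
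we find the least exponent $\theta(n)$ such that the number of classes
in $\GL(n,q)$ is at most $q^{\theta(n)+o(1)}$
(Theorem~\ref{FiniteFields}). This exponent is less than $n/4$.

Several earlier ideas are used. Describing extensions by cocycles
modulo a normalizer goes back to Zassenhaus's work on space
groups~\cite{Zassenhaus}. Subgroups of a given finite extension of a
torus are described by lattices and cohomology in \cite{Greenlees}, and
in prime degree in \cite{BFO}. Zeta functions counting sublattices were
introduced by Solomon~\cite{Solomon}, and Lemma~\ref{Weighted} is a
weighted form of a theorem of Bushnell and Reiner~\cite{BR}. That
theory was applied to subgroups of a crystallographic group in
\cite{dSMS}, and du~Sautoy~\cite{dS} used zeta functions to count
$p$-groups. We do not use the classification of finite simple groups.

Sections~\ref{Hulls}--\ref{Extensions} construct the lists, and
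Sections~\ref{Counting} and \ref{Large} count them. Finite fields are
the subject of Section~\ref{Finite}.

\section{Preliminaries}

Every finite subgroup of $\GL(n,\C)$ is conjugate to a subgroup of the
unitary group $\Un(n)$. Subgroups of $\Un(n)$ that are conjugate in
$\GL(n,\C)$ are conjugate in $\Un(n)$. The same holds for any complex
reductive group and a maximal compact subgroup. So we fix a closed
subgroup $K$ of $\Un(n)$, and classify its finite subgroups up to
$K$-conjugacy. Every compact Lie group arises as such a $K$.

\begin{notation}
For a matrix group $H$, we write $\C[H]$ for its linear span, $H^\circ$
for its identity component, and $H^e$ for the subgroup generated by
$e$th powers. If $D$ is abelian then $D[k]=\{d\in D\mid d^k=1\}$. A
\emph{sublattice} of a lattice over a group or ring is always a
submodule of finite index.
\end{notation}

Our method has four steps.
\begin{itemize}
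\item[(1)] Enlarge each finite $G\leq K$ canonically to a finite
extension $H$ of a torus, so that only finitely many $H$ occur up to
conjugacy.
\item[(2)] List the finite $H$-submodules of $H^\circ$.
\item[(3)] Solve the extension problem for all of these modules at
once.
\item[(4)] Remove the redundancy caused by $N_K(H)$.
\end{itemize}

\subsection{Cohomology}

\begin{lemma}\label{Torus}
Let $T$ be a group of order $t$ acting on a torus $D$, and let
$i\geq1$. Every class in $H^i(T,D)$ contains a cocycle with values in
$D[t]$. Hence $H^i(T,D)$ is finite.
\end{lemma}
\begin{proof}
The $t$th power map is surjective on $D$ and annihilates $H^i(T,D)$. By
the long exact sequence, $H^i(T,D[t])$ maps onto $H^i(T,D)$.
\end{proof}

\subsection{Maximal orders}\label{Orders}

Let $S$ be a finite group, and let $X$ be a $\Z S$-lattice in whose
character the irreducible character $\chi$ has multiplicity $m_\chi$.
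Products indexed by $\chi$ are taken over representatives of the Galois
conjugacy classes of irreducible characters. For a prime $\ell$, put
$X_\ell=X\otimes\Z_\ell$, and let $\Lambda$ be a maximal order of
$\Q_\ell S$ containing $\Z_\ell S$. The following facts are in
\cite[\S\S 14, 17, 18, 41]{Reiner}.

The order $\Lambda$ is a direct product of rings
$\mathrm{Mat}(\chi(1)/r,\Delta)$, one for each $\chi$ and each prime
$\pp$ of $\Q(\chi)$ above $\ell$. Here $r$ is the local Schur index,
and $\Delta$ is a possibly non-commutative discrete valuation ring. Its
radical $P=\pi\Delta$ satisfies $P^r=\pp\Delta$ and $|\Delta/P|=\Np^r$.
All $\Lambda$-lattices are projective, and two of them are isomorphic
if they span the same $\Q_\ell S$-module. If $\ell\nmid|S|$ then
$\Lambda=\Z_\ell S$, $r=1$, and we may take $\pi=\ell$.

By Morita equivalence, the $\Lambda$-sublattices of $Y=X_\ell\Lambda$
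correspond to tuples of sublattices of the modules $\Delta^h$, where
$h=m_\chi/r$. Each composition factor of a quotient of $\Delta^h$
contributes $\Np^{\chi(1)}$ to the index in $Y$. A sublattice of
$\Delta^h$ is the row span of a unique \emph{Hermite matrix}. This is
an upper triangular matrix with diagonal $\pi^{a_1},\ldots,\pi^{a_h}$,
whose entries above $\pi^{a_j}$ lie in a fixed set of residues modulo
$P^{a_j}$ containing $0$. Counting Hermite matrices gives Hey's formula
\begin{equation}\label{Hey}
\sum_{M}|Y:M|^{-z}=\prod_{\chi}\prod_{\pp\mid\ell}\,
\prod_{j=0}^{m_\chi/r-1}\big(1-\Np^{\,rj-\chi(1)z}\big)^{-1},
\end{equation}
where $M$ ranges over the $\Lambda$-sublattices of $Y$.

\section{Hulls}\label{Hulls}

By Jordan's theorem, there is an explicit integer $J=J(n)\geq n$ such
that each finite $G\leq\Un(n)$ has an abelian normal subgroup $A$ of
index at most $J$. Put $e=J!$. Then $A^e\leq G^e\leq A$, and $A$ has
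rank at most $n$. So $G^e$ is abelian, and
\begin{equation}\label{Index}
|G:G^e|\leq Je^n.
\end{equation}
The algebra $\C[G^e]$ consists of all matrices that act as a scalar on
each common eigenspace of $G^e$. Hence $(K\cap\C[G^e])^\circ$ is a
torus, and it is normalized by $G$ if $G\leq K$.

\begin{definition}
The \emph{hull} of a finite subgroup $G$ of $K$ is
\[
\widehat G=G\,(K\cap\C[G^e])^\circ.
\]
A \emph{frame} is the hull of some finite subgroup of $K$. A
\emph{supplement} in a frame $H$ is a finite subgroup $G$ such that
$GH^\circ=H$.
\end{definition}

\begin{lemma}\label{HullFacts}\
\begin{itemize}
\item[(i)] $\C[\widehat G^{\,e}]=\C[G^e]$.
\item[(ii)] $G$ is irreducible, monomial, primitive, or solvable if and
only if $\widehat G$ is.
\item[(iii)] If $G$ is a supplement in a frame $H$, then
$\widehat G\leq H$. Equality holds if and only if $\C[G^e]=\C[H^e]$.
Otherwise $\dim\widehat G<\dim H$.
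\end{itemize}
\end{lemma}
\begin{proof}
If $g\in G$ and $d\in\widehat G^\circ$, then
$(gd)^e\in g^e\widehat G^\circ\subseteq\C[G^e]$. This proves (i).

Since $\widehat G\subseteq\C[G]$, the two groups have the same
invariant subspaces. If $G$ permutes the summands of a direct
decomposition of $\C^n$, then $G^e$ fixes each summand, because
$n!\mid e$. So $\widehat G^\circ$ does too. The claim about solvability
holds because $\widehat G^\circ$ is abelian.

By (i), $H^\circ=(K\cap\C[H^e])^\circ$, and this contains
$\widehat G^\circ$. Thus $\widehat G\leq H$, with equality if the two
tori have the same dimension, and in particular if $\C[G^e]=\C[H^e]$.
The converse is (i).
\end{proof}

The first part of the next lemma is familiar from \cite{BS}.

\begin{lemma}\label{Base}
Let $H$ be a frame, $D=H^\circ$, $t=|H:D|$, and $k=t^2$. There is a
supplement $F$ in $H$ such that $F\cap D=D[k]$ and
\[
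N_K(H)=(N_K(H)\cap N_K(F))\,D.
\]
The group $\Gamma$ of automorphisms of $H$ induced by
$N_K(H)\cap N_K(F)$ is finite.
\end{lemma}
\begin{proof}
By Lemma~\ref{Torus} with $i=2$, there is a supplement $F_1$ such that
$F_1\cap D=D[t]$. Put $F=F_1D[k]$. If $x\in N_K(H)$, then $F_1/D[t]$
and $F_1^x/D[t]$ are complements of $D/D[t]$ in $H/D[t]$. They differ
by a $1$-cocycle, which is cohomologous to one with values in
$D[k]/D[t]$. Thus $F_1^{xd}\leq F$ for some $d\in D$, and $xd$
normalizes $F$.

An element of $\Gamma$ is determined by its actions on $F$ and on the
character lattice of $D$. The compact group $N_K(H)$ induces a finite
group on that lattice.
\end{proof}

\begin{proposition}\label{FinitelyMany}
There are only finitely many $K$-conjugacy classes of frames.
\end{proposition}
\begin{proof}
Suppose first that $K=\Un(n)$, and let $H=\widehat G$. The group
$\Un(n)\cap\C[G^e]$ is connected, so it is $D$. Hence $t\leq Je^n$ by
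\eqref{Index}, and the order of $FD[2]$ is bounded in terms of $n$.
Since $D=\Un(n)\cap\C[D[2]]$, the frame is determined by $FD[2]$ and
its subgroup $D[2]$. There are finitely many groups of bounded order,
and each has finitely many representations of degree $n$ up to
equivalence. This settles the case $K=\Un(n)$.

In general, let $H'$ be the hull of $G$ in $\Un(n)$. Then $\widehat G$
is an open subgroup of $K\cap H'$, and $K\cap H'$ has finitely many
open subgroups. Also $K\cap H'$ is a point stabilizer for the action of
$K$ on $\Un(n)/H''$, where $H''$ belongs to a finite list of frames in
$\Un(n)$. A smooth action of a compact Lie group on a compact manifold
has finitely many conjugacy classes of point
stabilizers~\cite[Chapter~IV, \S 1]{Bredon}.
\end{proof}

\section{Diagonal subgroups}\label{Diagonal}

\begin{notation}
Fix a frame $H$, and let $D$, $t$, $k$, $F$, $\Gamma$ be as in
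Lemma~\ref{Base}. Put $T=H/D$ and $X=\mathrm{Hom}(D,\Un(1))$. For a
$\Z T$-lattice $U$, let $U^\vee$ be the torus $\mathrm{Hom}(U,\Un(1))$.
A homomorphism $\sigma\colon U\to X$ has a dual
$\sigma^\vee\colon D\to U^\vee$.
\end{notation}

Taking annihilators matches the finite $T$-submodules $A$ of $D$ with
the $T$-sublattices $L$ of $X$. We have $|A|=|X:L|$ and $D/A=L^\vee$.
Each $A$ is uniquely a product $A_0\times A_1$, where $|A_0|$ divides a
power of $t$ and $|A_1|$ is coprime to $t$. We list the two kinds of
factor separately.

\subsection{The modules of order coprime to $t$}

We apply Section~\ref{Orders} with $S=T$, fixing the Morita
equivalences once for each prime $\ell\nmid t$.

\begin{definition}
An \emph{array} $\mathsf a$ assigns an $m_\chi\times m_\chi$ Hermite
matrix to each pair $(\chi,\pp)$ such that $\pp\nmid t$. All but
finitely many of these matrices are identity matrices. Let
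$A(\mathsf a)\leq D$ be the annihilator of the sublattice of $X$ whose
completion at $\ell$ is given by $\mathsf a$ if $\ell\nmid t$, and is
$X_\ell$ if $\ell\mid t$.
\end{definition}

A sublattice may be prescribed independently at finitely many primes,
and is determined by its completions. This gives the following.

\begin{lemma}\label{Arrays}
The map $\mathsf a\mapsto A(\mathsf a)$ is a bijection from the set of
arrays to the set of finite $T$-submodules of $D$ of order coprime to
$t$.
\end{lemma}

\subsection{The remaining modules}

By the Jordan--Zassenhaus theorem~\cite[\S 26]{Reiner}, the
$T$-sublattices of $X$ lie in finitely many isomorphism classes. So
there is a finite set $\mathcal U$ of $\Z T$-lattices, containing $X$,
with the following property: if $U\in\mathcal U$ and $M$ is a
sublattice such that $tU\leq M<U$, then $M$ is isomorphic to a member
of $\mathcal U$.

\begin{definition}
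For each such pair $(U,M)$, choose one injective $T$-homomorphism
$\sigma\colon U'\to U$ with $U'\in\mathcal U$ and image $M$. These
finitely many maps are the \emph{letters}. A word
$w=\sigma_1\cdots\sigma_a$ is \emph{admissible} if
\begin{itemize}
\item[(i)] $\sigma_i$ maps $U_i$ to $U_{i-1}$, where $U_0=X$ and
$U_1,\ldots,U_a\in\mathcal U$;
\item[(ii)] $\sigma_i\sigma_{i+1}(U_{i+1})+tU_{i-1}=\sigma_i(U_i)$ for
$0<i<a$.
\end{itemize}
Let $\sigma_w\colon U_a\to X$ be the composite. The empty word is
admissible, with $\sigma_w=\mathrm{id}_X$.
\end{definition}

After choosing bases, the letters are integer matrices and $\sigma_w$
is their product. The conditions involve only the first letter and
adjacent pairs of letters. So the admissible words are the words
accepted by a finite automaton.

\begin{proposition}\label{Words}
The map $w\mapsto\ker\sigma_w^\vee$ is a bijection from the set of
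admissible words to the set of finite $T$-submodules of $D$ of order
dividing a power of $t$.
\end{proposition}
\begin{proof}
Put $M_i=\sigma_1\cdots\sigma_i(U_i)$. The words satisfying (i)
correspond bijectively to the chains of sublattices
$X=M_0>M_1>\cdots>M_a$ such that $tM_{i-1}\leq M_i$. Condition (ii)
says that $M_{i+1}+tM_{i-1}=M_i$. We must show that each sublattice $L$
containing some $t^jX$ ends exactly one such chain.

Let $M_i=L+t^iX$. Then $M_{i+1}=L+tM_i$, so this sequence decreases
strictly until it reaches $L$. It satisfies $M_{i+1}+tM_{i-1}=M_i$.

Conversely, take an admissible chain with $M_a=L$. We claim that
$M_i=L+tM_{i-1}$ for $1\leq i\leq a$. This is true for $i=a$. If it is
true for $i+1$, then
\[
M_i=M_{i+1}+tM_{i-1}=L+tM_i+tM_{i-1}=L+tM_{i-1}.
\]
Hence $L$ determines the chain.
\end{proof}

\section{Extensions and conjugacy}\label{Extensions}

\begin{definition}
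Let $\sigma\colon U\to X$ be an injective $T$-homomorphism with finite
cokernel. The group $F$ acts on $U^\vee$ through $T$, so its subgroup
$D[k]$ acts trivially. Let $\mathcal E(\sigma)$ be the set of classes
in $H^1(F,U^\vee)$ whose restriction to $D[k]$ is the homomorphism
$d\mapsto\sigma^\vee(d)^{-1}$. If the cocycle $\delta$ represents such
a class, put
\[
G(\sigma,\delta)=\{fd\mid f\in F,\ d\in D,\ \sigma^\vee(d)=\delta(f)\}.
\]
\end{definition}

\begin{lemma}\label{Cocycles}
The map $\delta\mapsto G(\sigma,\delta)$ induces a bijection from
$\mathcal E(\sigma)$ to the set of $D$-conjugacy classes of supplements
$G$ in $H$ such that $G\cap D=\ker\sigma^\vee$.
\end{lemma}
\begin{proof}
We have $(fd)(f'd')=ff'\,d^{f'}d'$ and
$\delta(ff')=\delta(f)^{f'}\delta(f')$. So the finite set
$G(\sigma,\delta)$ is a group. It is a supplement because $\sigma^\vee$
is surjective. Its element $fd$ lies in $D$ only if $f\in D[k]$, and
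then $\sigma^\vee(fd)=\sigma^\vee(f)\delta(f)=1$. Hence it meets $D$ in
$\ker\sigma^\vee$.

Conversely, given $G$, define $\delta(f)=\sigma^\vee(d)$ for any
$d\in D$ such that $fd\in G$. This is a cocycle with the required
restriction, and the two constructions are mutually inverse.
Conjugation by $u\in D$ multiplies $\delta$ by the coboundary
$f\mapsto\sigma^\vee(u)^{1-f}$, and every coboundary has this form.
\end{proof}

The restriction of $\sigma^\vee$ to $D[k]$ depends only on the
composite $U\to X/kX$. Define the \emph{state} of an admissible word
$w$ to be the domain of $\sigma_w$ together with this composite. There
are finitely many states, and the state of $w\sigma$ is determined by
the letter $\sigma$ and the state of $w$. The finite set
$\mathcal E(\sigma_w)$ depends only on the state. So one finite table
of representative cocycles, indexed by states, solves all of the
extension problems.

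\begin{remark}
The duals of the letters replace the surjective endomorphisms of
\cite[\S\S 8--10]{BFO}. They always exist because they are allowed to
map between finitely many different tori.
\end{remark}

\begin{definition}
A \emph{label} for $H$ is a triple $\lambda=(w,\delta,\mathsf a)$. Here
$w$ is an admissible word, $\delta$ is a cocycle tabulated for the
state of $w$, and $\mathsf a$ is an array. Put
\[
G_\lambda=G(\sigma_w,\delta)\,A(\mathsf a).
\]
\end{definition}

Generators of $G(\sigma_w,\delta)$ and of $A(\mathsf a)$ are found by
inverting the integer matrices that define the two sublattices.

\begin{proposition}\label{Labels}
Each supplement in $H$ is $D$-conjugate to $G_\lambda$ for exactly one
label $\lambda$.
\end{proposition}
\begin{proof}
By Lemma~\ref{Arrays} and Proposition~\ref{Words}, a finite
$T$-submodule of $D$ is $A=A_0\times A(\mathsf a)$, with
$A_0=\ker\sigma_w^\vee$, for unique $w$ and $\mathsf a$. The order of
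$A(\mathsf a)$ is coprime to $|F|$. Therefore
$H^1(F,D/A_0)\to H^1(F,D/A)$ is an isomorphism, and a homomorphism
$D[k]\to D/A_0$ is determined by its composite with $D/A_0\to D/A$. By
Lemma~\ref{Cocycles}, multiplication by $A(\mathsf a)$ is thus a
bijection from the $D$-classes of supplements meeting $D$ in $A_0$ to
those meeting $D$ in $A$. The former are indexed by the tabulated
cocycles.
\end{proof}

Hence the finite group $\Gamma$ acts on the labels. Order the labels in
any fixed way, say lexicographically.

\begin{definition}
Let $\mathcal L^*(H)$ be the set of groups $G_\lambda$ such that
$\C[G_\lambda^e]=\C[H^e]$ and $\lambda$ is least in its $\Gamma$-orbit.
\end{definition}

\begin{theorem}\label{Classification}
Let $H_1,\ldots,H_v$ represent the conjugacy classes of frames in $K$.
\begin{itemize}
\item[(i)] $\mathcal L^*(H_1)\cup\cdots\cup\mathcal L^*(H_v)$ is a
complete and irredundant list of the finite subgroups of $K$ up to
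conjugacy.
\item[(ii)] The irreducible, monomial, primitive, or solvable groups
are listed by retaining only the $H_i$ with the same property.
\item[(iii)] For $K=\Un(n)$, there is an algorithm that computes from
$n$ the frames $H_i$ and, for each of them, $F$, $\Gamma$, the letters,
and the table of cocycles.
\end{itemize}
\end{theorem}
\begin{proof}
Forming the hull commutes with conjugation in $K$. So each finite
subgroup is conjugate to a group with hull $H_i$ for a unique $i$, and
an element conjugating one such group to another normalizes $H_i$. Now
(i) and (ii) follow from Lemmas~\ref{HullFacts} and \ref{Base} and
Proposition~\ref{Labels}.

Let $K=\Un(n)$. Call $D$ a block scalar torus if it consists of all
unitary matrices that are scalar on the summands of some orthogonal
decomposition of $\C^n$. The frames are precisely the groups $H$ such
that $D=H^\circ$ is a block scalar torus, $|H:D|\leq Je^n$, and
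$H^e\leq D$. Indeed, such a group has a supplement $F$ by
Lemma~\ref{Torus}, and it is the hull of $FD[2e]$.

Thus a frame is specified by boundedly many matrices. Given finitely
many matrices with algebraic entries, the assertion that they specify
valid choices of the $H_i$, $F$, and $\Gamma$ is a first-order sentence
about the real field. It is decidable by Tarski's theorem. Valid
choices exist over the real numbers, and hence over the real algebraic
numbers, so a search finds one. A second search finds $\mathcal U$ and
the letters, since each candidate needs only a finite check. The
cocycle tables are calculations in
$H^1(F,U^\vee)\cong H^2(F,\mathrm{Hom}(U,\Z))$, by integer linear
algebra.
\end{proof}

\section{The number of conjugacy classes}\label{Counting}

For $S$ and $X$ as in Section~\ref{Orders}, put
\[
\zeta_{S,X}(z)=\prod_\chi\prod_{j=0}^{m_\chi-1}
\zeta_{\Q(\chi)}(\chi(1)z-j),
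\]
where $\zeta_{\Q(\chi)}$ is the Dedekind zeta function. A
\emph{Dirichlet polynomial} is a finite sum $\sum c_mm^{-z}$ with
$c_m\in\Q$.

For $\omega=1$, the next lemma was conjectured by Solomon
\cite{Solomon} and proved by Bushnell and Reiner~\cite{BR} using zeta
integrals. We give a direct proof.

\begin{lemma}\label{Weighted}
Let $k\geq1$, and let $\omega$ be an integer-valued function on the
$S$-sublattices of $X_\ell$. Suppose that $\omega(L)=\omega(L')$
whenever some $S$-isomorphism $L\to L'$ is congruent to the identity
modulo $kX_\ell$. Then $\sum_L\omega(L)|X_\ell:L|^{-z}$ is the Euler
factor of $\zeta_{S,X}$ at $\ell$, multiplied by a polynomial in
$\ell^{-z}$. The polynomial is $1$ if $\omega=1$ and $\ell\nmid|S|$.
\end{lemma}
\begin{proof}
The last claim is \eqref{Hey}. In general, choose an integer $c>0$ such
that $c\Lambda\subseteq\Z_\ell S$. Put $Y=X_\ell\Lambda$ and $N=ckY$,
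so that $N\leq kX_\ell$. For a $\Lambda$-sublattice $M$ of $Y$, let
\[
W(M)=\sum_{L\leq X_\ell,\ L\Lambda=M}\omega(L)\,|M:L|^{-z}.
\]
Each such $L$ contains $cM$, so $W(M)$ is a polynomial in $\ell^{-z}$.
The series in the lemma is $|Y:X_\ell|^z\sum_MW(M)|Y:M|^{-z}$.

We claim that $W(M)=W(M+N)$. The modules $M$ and $M+N$ are isomorphic
and projective, and both map onto $(M+N)/N$. So each is the direct sum
of a projective cover of $(M+N)/N$ and a summand that maps to zero. The
latter summands are isomorphic by the Krull--Schmidt theorem. Hence
there is a $\Lambda$-isomorphism $\phi\colon M\to M+N$ congruent to the
identity modulo $N$. Since $N\leq kX_\ell$, we have $L\leq X_\ell$ if
and only if $\phi(L)\leq X_\ell$, and in that case
$\omega(L)=\omega(\phi(L))$. This proves the claim.

Let $M'$ range over the finitely many $\Lambda$-lattices between $N$
and $Y$. By the claim and M\"obius inversion, there are polynomials
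$W'(M')$ such that $W(M)=\sum_{M'\geq M}W'(M')$ for all $M$. Thus
\[
\sum_MW(M)|Y:M|^{-z}=
\sum_{M'}W'(M')|Y:M'|^{-z}\sum_{M\leq M'}|M':M|^{-z}.
\]
As $M'\cong Y$, each inner sum equals \eqref{Hey}. The factors of
\eqref{Hey} are among those of the Euler factor of $\zeta_{S,X}$. So
our series divided by that Euler factor is a Laurent polynomial in
$\ell^{-z}$. It is also a power series, and hence a polynomial.
\end{proof}

\begin{definition}
Let $H$ be a frame and $\gamma\in N_K(H)$. Put
$Z(H,\gamma)=\sum|G|^{-z}$, summed over the $H^\circ$-classes of
supplements $G$ in $H$ that are fixed by $\gamma$. Let $Z^*(H,\gamma)$
be the part of this sum for which $\widehat G=H$.
\end{definition}

\begin{proposition}\label{EulerProduct}
Let $S$ be the finite group induced on $X$ by $\langle H,\gamma\rangle$.
Then $Z(H,\gamma)$ is the product of $\zeta_{S,X}$ and a Dirichlet
polynomial.
\end{proposition}
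\begin{proof}
By Lemma~\ref{Base}, we may assume that $\gamma$ normalizes $F$.
Lemma~\ref{Cocycles} gives
\[
Z(H,\gamma)=t^{-z}\sum_L\omega(L)|X:L|^{-z},
\]
where $L$ ranges over the $S$-sublattices of $X$, and $\omega(L)$ is
the number of fixed points of $\gamma$ on
$\mathcal E(L\hookrightarrow X)$.

The quotient of $L^\vee$ by its torsion subgroup is uniquely divisible.
Hence
\[
H^1(F,L^\vee)=\bigoplus_\ell
H^1(F,\mathrm{Hom}(L_\ell,\Q_\ell/\Z_\ell)).
\]
The action of $\gamma$ and the condition on the restriction to $D[k]$
respect this decomposition. So
$\omega(L)=\prod_\ell\omega_\ell(L_\ell)$, where $\omega_\ell=1$ if
$\ell\nmid t$. Moreover, $\omega_\ell(L_\ell)$ depends only on the
$S$-module $L_\ell$ with its map to $X_\ell/kX_\ell$. The sum is
therefore an Euler product, and Lemma~\ref{Weighted} applies to each
factor.
\end{proof}

\begin{proposition}\label{Sieve}
$Z^*(H,\gamma)-Z(H,\gamma)$ is a finite rational linear combination of
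series $Z(H',\gamma')$, where $H'\leq H$ is a frame such that
$H'H^\circ=H$ and $\dim H'<\dim H$.
\end{proposition}
\begin{proof}
Let $\mathcal H$ be the set of hulls of supplements in $H$. We first
show that $D$ has finitely many orbits on $\mathcal H$. The commutative
semisimple algebra $\C[H^e]$ has finitely many subalgebras, so there
are finitely many tori $H'^\circ$ with $H'\in\mathcal H$. The index
$|H':H'^\circ|$ is bounded, by Proposition~\ref{FinitelyMany}. Hence
there are finitely many groups $B=H'\cap D$. Finally, $H'/B$ is a
complement of the torus $D/B$ in $H/B$, and Lemma~\ref{Torus} applies.

A $D$-class of supplements fixed by $\gamma$ determines a $D$-orbit in
$\mathcal H$ fixed by $\gamma$. Choose $H'$ in such an orbit, and
choose $\gamma'\in\gamma D$ normalizing $H'$. Let $\Omega$ be the set
of $H'^\circ$-classes of groups with hull $H'$. These groups are
supplements in $H$. By Lemma~\ref{Base}, $N_D(H')$ induces a finite
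group $C$ on $\Omega$, and $C$ is normalized by $\gamma'$.

The $\gamma$-fixed $D$-classes of supplements with hull in the orbit of
$H'$ correspond to the $\gamma'$-fixed orbits of $C$ on $\Omega$. Among
groups of a given order, the number of such orbits is the average over
$u\in C$ of the number of fixed points of $\gamma'u$. So this part of
$Z(H,\gamma)$ is $|C|^{-1}\sum_{u\in C}Z^*(H',\gamma'u)$.

The orbit $\{H\}$ contributes $Z^*(H,\gamma)$. All other $H'$ have
smaller dimension, by Lemma~\ref{HullFacts}. The result follows by
induction on $\dim H$.
\end{proof}

\begin{theorem}\label{Zeta}
Let $K$ be a compact Lie group, and let $f(m)$ be the number of its
conjugacy classes of subgroups of order $m$. Then
\[
\sum_{m\geq1}f(m)m^{-z}=\sum_iP_i(z)\,\zeta_{S_i,X_i}(z),
\]
a finite sum in which each $P_i$ is a Dirichlet polynomial and $X_i$ is
a lattice for a finite group $S_i$. In particular, the series continues
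meromorphically to $\C$.

The same holds if we count only the groups whose hulls lie in chosen
conjugacy classes of frames. For the irreducible subgroups of
$\GL(n,\C)$, each $S_i$ may be taken to be a transitive group of degree
dividing $n$, with permutation lattice $X_i$.
\end{theorem}
\begin{proof}
By Theorem~\ref{Classification} and the orbit-counting lemma, a frame
$H$ contributes $|\Gamma|^{-1}\sum_{\gamma\in\Gamma}Z^*(H,\gamma)$. Now
apply Propositions~\ref{EulerProduct} and \ref{Sieve}.

Let $K=\Un(n)$. The characters of $D$ on its $s$ common eigenspaces
form a basis of $X$, and $N_K(H)$ permutes this basis. If $H$ is
irreducible, then it is transitive on the eigenspaces, and $s\mid n$.
The eigenspaces of $H'^\circ$, for $H'$ as in Proposition~\ref{Sieve},
are sums of those of $D$. So $H'$ permutes them transitively too.
\end{proof}

Thus the counting function has the property that Higman conjectured for
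the number of groups of order $p^a$.

\begin{corollary}
There is an integer $N$, depending only on $K$, with the following
property. Fix positive integers $a_1,\ldots,a_v$ and a divisor $m_0$ of
a power of $N$. For distinct primes $\ell_i\nmid N$, the number
$f(m_0\ell_1^{a_1}\cdots\ell_v^{a_v})$ is given by a polynomial in the
$\ell_i$ that depends only on their residues modulo $N$. The same holds
for $f_n$.
\end{corollary}
\begin{proof}
Let $N$ be divisible by all $|S_i|$ and by all integers in the support
of the $P_i$. For $\ell\nmid N$, the Euler factor of
$\zeta_{\Q(\chi)}(\chi(1)z-j)$ is $(1-\ell^{d(j-\chi(1)z)})^{-g}$,
where $d$ and $g$ depend only on $\ell$ modulo $N$.
\end{proof}

\section{Irreducible groups of large order}\label{Large}

In this section $K=\Un(n)$ and $n\geq2$.

\begin{notation}
Let $b$ be the multiplicative function such that
$b(p^a)=1+(p^a-1)/(p-1)$. Let $\beta(S)$ be the number of conjugacy
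classes of cyclic subgroups of a finite group $S$. This is also the
number of Galois classes of irreducible characters of $S$. Let
$E\leq\Sym(n)$ be a regular abelian group of squarefree exponent; it is
unique up to conjugacy.
\end{notation}

Note that $b(s)<b(n)$ if $s$ is a proper divisor of $n$.

\begin{lemma}\label{Cyclic}
$\beta(S)\leq b(|S|)$, with equality if and only if $S$ is abelian of
squarefree exponent.
\end{lemma}
\begin{proof}
For a set $\varpi$ of primes, let $\beta_\varpi(S)$ count the classes
of cyclic $\varpi$-subgroups. We prove that
$\beta_\varpi(S)\leq b(|S|_\varpi)$ by induction on $|\varpi|$. Let
$p\in\varpi$, put $\varpi_0=\varpi\setminus\{p\}$, and let $P$ be a
Sylow $p$-subgroup. A non-trivial cyclic $p$-group has at least $p-1$
generators. So $P$ has at most $b(|P|)$ cyclic subgroups, with equality
only if its exponent divides $p$. Let $C\leq P$ range over
representatives of the $S$-classes of cyclic $p$-subgroups. Then
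\[
\beta_\varpi(S)\leq\sum_C\beta_{\varpi_0}(C_S(C))
\leq\sum_Cb(|C_S(C)|_{\varpi_0})\leq b(|P|)\,b(|S|_{\varpi_0}).
\]

Suppose that equality holds when $\varpi$ consists of all prime
divisors of $|S|$. Then $P$ has exponent $p$, and no two of its cyclic
subgroups are conjugate. Each is therefore normal, and hence central,
in $P$. Also $C_S(C)$ has $p$-power index in $S$. So $P$ is central in
$S$, for every $p$. The converse is clear.
\end{proof}

\begin{lemma}\label{Pole}
Let $S$ be transitive of degree dividing $n$, with permutation lattice
$X$. The only pole of $\zeta_{S,X}$ with $\mathrm{Re}\,z>1-1/n$ is at
$z=1$. It has order at most $b(n)$, with equality if and only if $S$ is
permutation isomorphic to $E$.
\end{lemma}
\begin{proof}
Let $S_0$ be the normal closure of a point stabilizer. By Frobenius
reciprocity, $m_\chi\leq\chi(1)$, with equality if and only if
$S_0\leq\ker\chi$. The factor indexed by $(\chi,j)$ has its pole at
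$(j+1)/\chi(1)$. This is $1$ if $j+1=m_\chi=\chi(1)$, and is at most
$1-1/n$ otherwise. No factor vanishes at $1$. So the order of the pole
is $\beta(S/S_0)$. Now $|S:S_0|$ divides $n$, and equals $n$ only if
$S$ is regular of degree $n$. Apply Lemma~\ref{Cyclic}.
\end{proof}

We use the following Tauberian theorem~\cite[Appendix~A]{CLT}. Suppose
that $Z(z)=\sum c_mm^{-z}$ has non-negative coefficients and converges
for $\mathrm{Re}\,z>1$. Suppose also that $Z$ continues to a half-plane
$\mathrm{Re}\,z>1-\eta$, with polynomial growth in $|\mathrm{Im}\,z|$,
and that its only pole there is at $1$ and has order $b\geq 1$. Then
$\sum_{m\leq x}c_m=xQ(\log x)+O(x^{1-\epsilon})$ for some $\epsilon>0$.
Here $Q$ is a polynomial of degree $b-1$ with leading coefficient
$\lim_{z\to1}(z-1)^bZ(z)/(b-1)!$.

\begin{theorem}\label{Asymptotic}
For each $n\geq2$ there are $\epsilon>0$ and a polynomial $Q_n$ of
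degree $b(n)-1$, with leading coefficient $\kappa_n>0$, such that
\[
\sum_{m\leq x}f_n(m)=x\,Q_n(\log x)+O(x^{1-\epsilon}).
\]
All but a proportion $O(1/\log x)$ of these classes consist of monomial
groups with permutation part $E$.
\end{theorem}
\begin{proof}
Let $D$ be the full diagonal torus of $\Un(n)$ and put
$H_E=D\rtimes E$. This is an irreducible frame, being the hull of
$D[2e]E$. Since $D$ is self-centralizing,
Proposition~\ref{EulerProduct} and Lemma~\ref{Pole} show that a series
$Z(H,\gamma)$ used in the proof of Theorem~\ref{Zeta} can have a pole
of order $b(n)$ only if $H$ is conjugate to $H_E$ and $\gamma\in H$.
The frames $H'$ in Proposition~\ref{Sieve} have dimension less than
$n$, so are not of this kind.

The group $H_E$ fixes each $D$-class of its supplements, and
$N_K(H_E)/H_E\cong\Aut(E)$. Therefore both $\sum f_n(m)m^{-z}$ and the
contribution of $H_E$ to it are equal to
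\begin{equation}\label{Main}
Z(H_E,1)/|\Aut(E)|
\end{equation}
plus terms whose pole at $1$ has order less than $b(n)$.

Each Euler factor of $Z(H_E,1)$ has non-negative coefficients, and is
non-zero because $H_E$ has supplements. It converges at $z=1$ by
Lemma~\ref{Weighted}. So the Dirichlet polynomial in
Proposition~\ref{EulerProduct} does not vanish at $1$, and \eqref{Main}
has a pole of order exactly $b(n)$. Dedekind zeta functions have
polynomial growth in vertical strips. The Tauberian theorem thus
applies to both series, and gives the same leading term.
\end{proof}

\begin{proposition}\label{Constant}
Let $\rho_d$ be the residue at $1$ of the Dedekind zeta function of the
$d$th cyclotomic field. If $n$ is squarefree, then
\[
\kappa_n=\frac{1}{n\,\varphi(n)\,(b(n)-1)!}\,
\prod_{\ell\mid n}\Big(2-\frac1\ell\Big)\prod_{d\mid n}\rho_d .
\]
\end{proposition}
\begin{proof}
Here $E=C_n$, and $Z(H_E,1)=n^{-z}\sum_L|H^1(E,L^\vee)|\,|\Z E:L|^{-z}$
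because $H_E$ splits. By duality and periodicity, the weight of $L$ is
the order of the Tate group $\hat H^0(E,L)$.

Let $\ell\mid n$. The ring $\Z_\ell E$ is a product of rings
$R=\mathcal O C_\ell$, where $\mathcal O$ is an unramified factor of
$\Z_\ell C_{n/\ell}$. Let $c$ be the size of the residue field of
$\mathcal O$, and put $u=c^{-z}$. The maximal order
$\Lambda=\mathcal O\times\mathcal O[e^{2\pi\mathrm i/\ell}]$ has the
same radical as the local ring $R$. The $\Lambda$-ideals in $R$ have
generating function $u/(1-u)^2$. Any other proper ideal $L$ corresponds
to one of the $c-1$ lines in $L\Lambda/\mathrm{rad}(L\Lambda)$ that are
not $\Lambda$-submodules, and is free over $R$. So the free ideals have
generating function $1+(c-1)u^2/(1-u)^2$.

If $C_{n/\ell}$ acts non-trivially on $\mathcal O$, then all weights
are $1$, and the total is $(1-u+cu^2)/(1-u)^2$. The numerator is $1$ at
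$z=1$. For the remaining factor, $c=\ell$. Free ideals have weight $1$
and $\Lambda$-ideals have weight $\ell$, so the total is
$(1+(\ell-2)u+\ell u^2)/(1-u)^2$. This numerator is $2-1/\ell$ at
$z=1$. The denominators give the Euler factor of $\zeta_{E,\Z E}$,
which is the product over $d\mid n$ of the cyclotomic zeta functions.
Now use \eqref{Main}.
\end{proof}

For example, $\GL(6,\C)$ has about $\frac{5\pi^2}{3888}\,x(\log x)^3$
classes of irreducible subgroups of order at most $x$, as $x\to\infty$.

\section{Linear groups over finite fields}\label{Finite}

Fix $n\geq2$, and let $q$ be a power of the prime $p$. Implied
constants in this section depend only on $n$.

\begin{remark}
By Brauer theory, the classes of subgroups of $\GL(n,q)$ of order
coprime to $p$ correspond to the classes of $p'$-subgroups $G$ of
$\GL(n,\C)$ such that $\mathrm{tr}(g^q)=\mathrm{tr}(g)$ for all
$g\in G$. So Theorem~\ref{Classification} classifies these groups for
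all $q$.
\end{remark}

We now count the irreducible groups with no restriction on their order.

\begin{definition}
For a transitive group $S$, let
$\theta(S)=\sum\lfloor m_\chi^2/4\rfloor$. This sum is over \emph{all}
irreducible characters $\chi$, and $m_\chi$ is the multiplicity of
$\chi$ in the permutation character. Let $\theta(n)$ be the maximum of
$\theta(S)$ over the transitive groups of degree $n$.
\end{definition}

If $S$ has degree $s$ dividing $n$, then $S\times C_{n/s}$ is
transitive of degree $n$. Hence
$\theta(S)\leq\theta(S\times C_{n/s})\leq\theta(n)$.

\begin{lemma}\label{Between}
Let $S$ be transitive of degree dividing $n$, with permutation lattice
$X$, and let $w\in Z(S)$. At most $q^{\theta(S)+o(1)}$ sublattices of
$X$ contain $(q-w)X$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a maximal order of $\Q S$ containing $\Z S$, and put
$Y=X\Lambda$. The map $L\mapsto L\Lambda$ has fibers of bounded size.
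So we count the $\Lambda$-lattices between $(q-w)Y$ and $Y$. This count
is a product over pairs $(\chi,\pp)$. On the $\chi$-component, $w$ acts
as a root of unity $\varepsilon\in\Q(\chi)$. Let $a$ be the $\pp$-adic
valuation of $q-\varepsilon$. In the notation of Section~\ref{Orders},
the factor at $(\chi,\pp)$ counts the lattices $M$ between
$P^{ra}\Delta^h$ and $\Delta^h$. It is $1$ if $a=0$.

Construct a triangular basis of $M$ by choosing a pivot of least
valuation at each step. After a permutation of coordinates, the $i$th
basis vector has leading entry $\pi^{a_i}$ in position $i$ and has all
entries in $P^{a_i}$, where $0\leq a_1\leq\cdots\leq a_h\leq ra$. Its
$j$th entry may be reduced modulo $P^{a_j}$. Furthermore,
\[
\sum_{i<j}(a_j-a_i)=\sum_{y=1}^{ra}
|\{i\mid a_i<y\}|\cdot|\{j\mid a_j\geq y\}|\leq ra\lfloor h^2/4\rfloor .
\]
Since $|\Delta/P|=\Np^r$ and
$r^2\lfloor h^2/4\rfloor\leq\lfloor m_\chi^2/4\rfloor$, the number of
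$M$ is at most
\[
h!\,(ra+1)^h\,\Np^{\,a\lfloor m_\chi^2/4\rfloor}.
\]
Multiply over the primes $\pp$ dividing $q-\varepsilon$. The factors
$h!(ra+1)^h$ contribute at most a fixed power of the number of ideal
divisors of $q-\varepsilon$, which is $q^{o(1)}$. The product of the
$\Np^a$ is at most $(q+1)^{[\Q(\chi):\Q]}$. Finally, $\chi$ has
$[\Q(\chi):\Q]$ Galois conjugates.
\end{proof}

Jordan's theorem is replaced by that of Larsen and
Pink~\cite[Theorem~0.2]{LP}. A subgroup $G$ of $\GL(n,q)$ has normal
subgroups $G_3\leq G_2\leq G_1$ such that $|G:G_1|=O(1)$, $G_1/G_2$ is
a direct product of simple groups of Lie type in characteristic $p$,
$G_2/G_3$ is an abelian $p'$-group, and $G_3$ is a $p$-group.

Suppose that $G$ is irreducible on $V=\F_q^n$. Then $G_3=1$. Since $G$
permutes the weights of $G_2$, the index of $C=C_{G_1}(G_2)$ in $G$ is
$O(1)$. Also $C=G_2R$, where $R=[C,C]$ is a central product of
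quasisimple groups of Lie type in characteristic $p$, and
$Z(R)\leq G_2$. Put
\[
\mathcal A=\F_q[G_2],\qquad D=\mathcal A^\times,\qquad H=GD.
\]
The algebra $\mathcal A$ is commutative and semisimple, so $D$ is
abelian of rank at most $n$. The group $DR$ is normal in $H$, has
center $D$, and has quotient $T=H/DR$ of order $O(1)$. We call
$(\mathcal A,R,H)$ a \emph{triple} of $G$.

If $M$ is a finite $T$-module of rank at most $n$, then $H^1(T,M)$ and
$H^2(T,M)$ have bounded rank and exponent. So they have order $O(1)$.

\begin{lemma}\label{Triples}
The triples of irreducible subgroups of $\GL(n,q)$ lie in
$(\log 2q)^{O(1)}$ conjugacy classes.
\end{lemma}
\begin{proof}
A composition factor of $V\otimes\overline{\F}_q$ for $R$ on which $j$
components act non-trivially has dimension at least $2^j$. So $R$ has
at most $n$ components. Each has order at most $q^{n^2}$. This leaves
$(\log2q)^{O(1)}$ choices for the universal cover $\widetilde R$.

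Apart from finitely many exceptional groups, Steinberg's theorems
\cite[\S\S 12--13]{Steinberg} describe the irreducible modules in
characteristic $p$ for a factor of $\widetilde R$. Each is a tensor
product of $O(\log 2q)$ Frobenius twists of restricted modules
$L(\mu)$. In dimension at most $n$, at most $\log_2n$ of these are
non-trivial. For restricted $\mu\neq0$, the dimension of $L(\mu)$
exceeds the rank and each coordinate of $\mu$. So there are
$(\log 2q)^{O(1)}$ irreducible modules of dimension at most $n$.

There are $O(1)$ isomorphism types of $\mathcal A$. By Clifford's
theorem, $V$ is a semisimple module for
$\mathcal A\otimes\F_q\widetilde R$. It is therefore determined by its
composition factors over $\overline{\F}_q$. Hence the pairs
$(\mathcal A,R)$ lie in $(\log2q)^{O(1)}$ classes.

Fix such a pair, and one of the $O(1)$ groups $T$. The outer
automorphism of $DR$ induced by an element of $T$ is determined by its
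images in $\Aut_{\F_q}(\mathcal A)$ and $\Out(R)$. The first group has
order at most $n!$. The second has order $(\log2q)^{O(1)}$, by the
description of the automorphisms of groups of Lie type
\cite[\S\S 10--11]{Steinberg}. For each outer action of $T$, there are
at most $|H^2(T,D)|=O(1)$ extensions $H$ of $DR$ by $T$ up to
equivalence. For each extension, the irreducible $H$-module $V$ is a
composition factor of the module induced from the given $DR$-module
$V$. This leaves $O(1)$ possibilities.
\end{proof}

\begin{theorem}\label{FiniteFields}
Let $I(n,q)$ be the number of conjugacy classes of irreducible
subgroups of $\GL(n,q)$.
\begin{itemize}
\item[(i)] $I(n,q)\leq q^{\theta(n)+o(1)}$ as $q\to\infty$.
\item[(ii)] If $q$ is odd, then $I(n,q)\geq q_0^{\theta(n)}/n!$, where
$q_0$ is the largest divisor of $q-1$ coprime to $n!$.
\end{itemize}
In particular, $I(n,q)=q^{\theta(n)+o(1)}$ as $q$ ranges over the
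powers of a fixed odd prime, or over the primes congruent to $-1$
modulo $2\cdot n!$.
\end{theorem}
\begin{proof}
(i) By Lemma~\ref{Triples}, we may fix the triple of $G$. The group
$B=G\cap D$ is a $T$-submodule of $D$ containing $D\cap R$. Also $G/BR$
is a complement of $DR/BR\cong D/B$ in $H/BR$. So each $B$ accounts for
at most $|H^1(T,D/B)|=O(1)$ classes. It remains to count the $B$.

The algebra $\mathcal A$ is a product of fields, one for each
homogeneous component of $V$ under $G_2$. Since $G$ permutes these
components transitively, $s=\dim\mathcal A$ divides $n$. Let $\Omega$
be the set of $s$ algebra homomorphisms
$\mathcal A\to\overline{\F}_q$. The $q$th power map induces a
permutation $w$ of $\Omega$ that commutes with $T$. The group $S$
generated by $w$ and the image of $T$ is transitive. The character
group of $D$ is $X/(q-w)X$, where $X=\Z\Omega$. As $w$ acts on this
quotient as multiplication by $q$, the $T$-submodules of $D$ correspond
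to the $S$-sublattices of $X$ containing $(q-w)X$. Apply
Lemma~\ref{Between}.

(ii) Choose $S$ of degree $n$ with $\theta(S)=\theta(n)$. Consider the
$S$-submodules $B$ of the group of diagonal matrices of order dividing
$q_0$. Let $\ell^a\|q_0$, so that $\ell\nmid|S|$. Graphs of linear maps
give at least $\Np^{\,a\lfloor m_\chi^2/4\rfloor}$ submodules of
$(\Delta/\ell^a\Delta)^{m_\chi}$. By Section~\ref{Orders}, there are
thus at least $q_0^{\theta(n)}$ choices for $B$.

Each group $(\{\pm1\}^n\times B)\rtimes S$ is irreducible, and $B$ is
its normal Hall subgroup for the primes greater than $n$. Two conjugate
groups of diagonal matrices are conjugate by a permutation matrix. So
each class arises from at most $n!$ choices of $B$.

For the last statement, $(q-1)/q_0$ is at most a constant multiple of
$\log q$ in the first case, and equals $2$ in the second.
\end{proof}

\begin{corollary}
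For each $n$ and all sufficiently large $p$, there are fewer than
$p^{n/4}$ affine primitive groups of degree $p^n$ up to permutation
isomorphism. No constant smaller than $1/4$ works for all $n$.
\end{corollary}
\begin{proof}
The number of these groups is $I(n,p)$. The rank $\sum m_\chi^2$ of a
transitive group of degree $n$ is at most $n$, and the trivial
character has multiplicity $1$. So $\theta(n)\leq(n-1)/4$. If $S$ is
regular of order $n$ and has $c$ conjugacy classes, then
$\theta(S)\geq(n-c)/4$. For $S\cong\Sym(j)$, the ratio $c/n$ tends to
$0$ as $j\to\infty$.
\end{proof}

\section{Overview}

In every degree $n$, we have obtained
\begin{itemize}
\item a complete and irredundant list of the finite subgroups of
$\GL(n,\C)$, built from finitely many computable data;
\item a finite formula for the number of groups of each order;
\item the asymptotic number of irreducible groups, and the structure of
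almost all of them;
\item the exponent of growth of the number of irreducible subgroups of
$\GL(n,q)$.
\end{itemize}

These results treat one degree at a time. We have not tabulated the
frames or the automata, and the search in
Theorem~\ref{Classification}~(iii) is not practical as it stands. It
does not replace lists that are uniform in the degree, such as those in
\cite{BFO}.

The invariant $\theta(n)$ explains a common feature of those lists. If
$n$ is prime or $n=4$, then every transitive group of degree $n$ is
multiplicity-free, so $\theta(n)=0$. The Hermite matrices for an
irreducible frame are then $1\times1$, and an array is just a string of
exponents. This first fails in degree $6$, where the regular action of
$\Sym(3)$ gives $\theta(6)=1$. Labels in that degree must also contain
residues modulo primes dividing the group order.

The known lists provide a check on our results. In degree $2$, those of
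\cite[\S\S 4, 11]{BFO} give
\begin{align*}
\sum_mf_2(m)m^{-z}={}&(2^{-z}+2\cdot8^{-z})\,\zeta(z)^2\\
&-(2^{-z}+4^{-z}+8^{-z}-2\cdot24^{-z}-2\cdot48^{-z}-120^{-z})\,\zeta(z).
\end{align*}
This has the form of Theorem~\ref{Zeta}, and yields the value
$\kappa_2=3/4$ of Proposition~\ref{Constant}.

\end{document}
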